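\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Cs}{C$^\ast$}
\newcommand{\rc}{\rtimes_{\mathrm r}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\IF}{\mathbb F}
\newcommand{\IN}{\mathbb N}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\acts}{\curvearrowright}
\newcommand{\ve}{\varepsilon}

\title[Amenable actions of exact groups on simple AF-algebras]
{Every countable exact group acts amenably on a unital simple AF-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Suzuki's theorem that free groups act amenably on unital
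simple AF-algebras. The same proof applies to every countable exact group.
Its main step shows that a topologically free Cantor action of an exact group
has an amenable almost one-to-one extension.
\end{abstract}
\maketitle

\section{Introduction}
Amenability for group actions on \Cs-algebras goes back to
Anantharaman-Delaroche \cite{AD}. Suzuki \cite{Suzeq} found that a non-amenable
group can act amenably on a simple \Cs-algebra, and for several years it was not
known whether the algebra could be unital and stably finite. He has now shown
that the free group $\IF_2$ acts amenably on a unital simple separable
AF-algebra \cite{Suz}. His proof takes place in a space $\Phi$ of subshifts
constructed by Frisch, Seward and Zucker \cite{FSZ}. It combines their theorems
on generic freeness and generic minimality in $\Phi$ with a new theorem on
generic amenability, which uses the geometry of the Cayley tree.

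Here we give a direct proof that needs neither $\Phi$ nor a tree. We start from
the full shift with its coordinate flips, where minimality is obvious. We then
make this action amenable by a modification that cannot affect minimality. The
modification is provided by the following theorem, whose proof is the whole of
Section \ref{section:proof}.

\begin{Thm}\label{Thm:ext}
Let $\Gamma$ be a countable group acting on a Cantor set $Y$. Let
$\Lambda<\Gamma$ be an exact subgroup which acts topologically freely on $Y$.
Then $\Gamma\acts Y$ has an almost one-to-one extension $\Gamma\acts X$ such
that $X$ is a Cantor set and $\Lambda\acts X$ is amenable.
\end{Thm}

A subgroup of $\Gamma$ that acts freely, or minimally, on $Y$ does so on $X$ as
well (Section \ref{subsection:ext}). We apply this to a lamplighter group.

\begin{Cor}\label{Cor:lamp}
Let $G$ be a countably infinite exact group, and let $G$ act on
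$H:=\bigoplus_G\IZ/2\IZ$ by the shift. Then $H\rtimes G$ has an amenable action
on a Cantor set whose restriction to $H$ is free and minimal.
\end{Cor}
\begin{proof}
The group $\Gamma:=H\rtimes G$ is exact, being an extension of exact groups. It
acts on $Y:=(\IZ/2\IZ)^G$ by
\[((h,g)y)(t):=h(t)+y(g^{-1}t)\quad\text{for }t\in G.\]
As $H$ is a dense subgroup of the compact group $Y$, it acts freely and
minimally. Suppose that $g\neq 1$. Any cylinder set leaves the two distinct
coordinates $t$ and $g^{-1}t$ unconstrained for some $t\in G$, so it contains a
point moved by $(h,g)$. Thus $\Gamma\acts Y$ is topologically free, and Theorem
\ref{Thm:ext} applies with $\Lambda=\Gamma$.
\end{proof}

The passage to AF-algebras now goes as in \cite{Suz}, with a semidirect product
in place of a direct product. Since free groups are exact, the next statement
contains Theorem 1.3 of \cite{Suz}.

\begin{Thm}\label{Thm:AF}
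Every countable exact group $G$ admits an amenable action on a unital simple
separable AF-algebra.
\end{Thm}
\begin{proof}
Every action of a finite group is amenable, so assume that $G$ is infinite. Take
$H\rtimes G\acts X$ from Corollary \ref{Cor:lamp} and put $A:=C(X)\rc H$. Write
$H$ as an increasing union of finite subgroups $H_n$. Since $X$ is a Cantor set,
$C(X)$ is the closure of an increasing union of finite-dimensional
$H_n$-invariant \Cs-subalgebras $D_n$. The union of the algebras
$D_n\rtimes H_n$ is dense in $A$, so $A$ is a unital separable AF-algebra. It is
simple because $H\acts X$ is free and minimal.

Let $G$ act on $A$ by $\alpha_g(fu_h):=(f\circ g^{-1})u_{ghg^{-1}}$. Then
\[A\rc G\cong C(X)\rc(H\rtimes G),\]
and this algebra is nuclear because $H\rtimes G\acts X$ is amenable. Hence
$\alpha$ is amenable, by Theorem 4.5 of \cite{AD}.
\end{proof}

The hypothesis cannot be weakened: a group with an amenable action on a non-zero
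unital \Cs-algebra is exact (\cite{OS}, Corollary 3.6).

The proof of Theorem \ref{Thm:ext} draws on two older ideas. The first is that
a countable group action becomes much simpler once a meager set is discarded.
This is seen in the generic hyperfiniteness theorem of Sullivan, Weiss and
Wright \cite{SWW}, and in the results of Conley, Jackson, Marks, Seward and
Tucker-Drob \cite{CJMST} on Borel asymptotic dimension over comeager sets. The
second is to glue witnesses of exactness along a slowly varying partition of
unity, as in Dadarlat and Guentner \cite{DG}; a related interpolation on trees
is used in \cite{Suz}. The closest earlier result that we know is due to Cortez
and G\'omez \cite{CG}, who showed that invariant probability measures of a
non-amenable group can disappear in an almost one-to-one extension.

Theorem \ref{Thm:ext} also extends Corollary 1.2 of \cite{Suz} from $\IF_2$ to
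exact groups. This is the one place where we use a theorem of \cite{FSZ}, and
Theorem \ref{Thm:AF} does not depend on it.

\begin{Cor}\label{Cor:prod}
Let $H$ be a countably infinite group and let $G$ be a countable exact group.
Then $H\times G$ has a free action on a Cantor set whose restriction to $H$ is
minimal and whose restriction to $G$ is amenable.
\end{Cor}
\begin{proof}
By Theorem 2 of the arXiv version of \cite{FSZ}, a countable group with a given
infinite normal subgroup has a free flow which is minimal under that subgroup.
The flow constructed there is a subshift over $\{0,1\}^{\IN}$, and hence a
Cantor set. Take such a flow for $H<H\times G$ and apply Theorem \ref{Thm:ext}
with $\Lambda=G$.
\end{proof}

\begin{Rem}
Our route bypasses the generic amenability theorem of \cite{Suz} (Theorem 1.1
there). For readers interested in that statement itself, Section
\ref{section:generic} gives a shortened proof. It is independent of the results
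above.
\end{Rem}

\section{Preliminaries}
We list the definitions and the standard results that we use. A general
reference is \cite{BO}.

\subsection*{Conventions}
Groups are discrete. For a group $\Lambda$ and $B\subset\Lambda$, we denote by
$\Prob(B)\subset\ell^1(\Lambda)$ the set of probability measures supported in
$B$. Left translation by $s\in\Lambda$ on $\ell^1(\Lambda)$ is written $s_\ast$.
An action is \emph{topologically free} if the fixed point set of each
non-trivial element has empty interior.

\subsection{Amenable actions and exact groups}
An action of a countable group $\Lambda$ on a compact Hausdorff space $X$ is
\emph{amenable} if, for every finite $S\subset\Lambda$ and every $\ve>0$, there
are a finite set $B\subset\Lambda$ and a continuous map
$\xi\colon X\to\Prob(B)$ with
\[\|\xi(sx)-s_\ast\xi(x)\|_1\leq\ve\quad\text{for all }s\in S,\ x\in X.\]
The group $\Lambda$ is \emph{exact} if and only if it has such an action on a
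non-empty space (\cite{BO}, Section 5.1). Restricting $\xi$ to one orbit then
gives a map $\mu\colon\Lambda\to\Prob(B)$ with
\begin{equation}\label{equation:exact}
\|\mu(sg)-s_\ast\mu(g)\|_1\leq\ve\quad\text{for all }s\in S,\ g\in\Lambda.
\end{equation}
Amenable groups and free groups are exact, and so are extensions of exact groups
by exact groups \cite{KW}.

\subsection{Crossed products}
The proof of Theorem \ref{Thm:AF} used three facts. Here the groups are
countable and $X$ is compact and metrizable.
\begin{enumerate}[(a)]
\item If $H$ is amenable and $H\acts X$ is free and minimal, then $C(X)\rc H$ is
simple \cite{KT}.
\item If $\Gamma\acts X$ is amenable, then $C(X)\rc\Gamma$ is nuclear
(\cite{BO}, Theorem 4.3.4).
\item An action of $G$ on a nuclear \Cs-algebra $A$ is amenable if and only if
$A\rc G$ is nuclear (\cite{AD}, Theorem 4.5).
\end{enumerate}

\subsection{Almost one-to-one extensions}\label{subsection:ext}
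Let $\pi\colon X\to Y$ be a continuous $\Gamma$-equivariant surjection of
compact metrizable spaces. We call $X$ an \emph{almost one-to-one extension} of
$Y$ if the points $x$ with $\pi^{-1}(\pi(x))=\{x\}$ are dense in $X$. Suppose
that this holds, and let $H<\Gamma$. If $H\acts Y$ is free, then clearly so is
$H\acts X$. If $H\acts Y$ is minimal, then a non-empty closed $H$-invariant
subset of $X$ maps onto $Y$. It therefore contains every one-point fiber, and so
equals $X$. Thus $H\acts X$ is minimal.

\section{Proof of Theorem \ref{Thm:ext}}\label{section:proof}
We first construct witnesses of amenability on dense open subsets of $Y$.

\begin{Lem}\label{Lem:key}
Let a countable exact group $\Lambda$ act topologically freely on a Cantor set
$Y$. Let $S\subset\Lambda$ be finite and let $\ve>0$. Then there are a finite
set $B\subset\Lambda$, a dense open set $O\subset Y$, and a locally constant map
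$\xi\colon O\to\Prob(B)$ such that
\[\|\xi(sy)-s_\ast\xi(y)\|_1\leq 3\ve
\quad\text{whenever }s\in S\text{ and }y,sy\in O.\]
\end{Lem}
\begin{proof}
The plan is to copy the map $\mu$ of \eqref{equation:exact} onto a sequence of
ever taller towers, and to blend the copies, giving priority to the earlier
towers.

We may assume that $S=S^{-1}$. Take $B$ and $\mu$ as in \eqref{equation:exact},
and positive integers $R_n$ with $\sum_{n\geq1}1/R_n\leq\ve$. Let $|\cdot|$ be
the word length on $\langle S\rangle$, and put
$F_n:=\{g\in\langle S\rangle:|g|\leq R_n\}$. Enumerate the non-empty clopen
subsets of $Y$ as $V_1,V_2,\ldots$. By topological freeness, $V_n$ contains a
point which is moved by every non-trivial element of the finite set
$F_n^{-1}F_n$. This point has a clopen neighborhood $U_n\subset V_n$ whose
translates $gU_n$, $g\in F_n$, are pairwise disjoint. The open set
$O:=\bigcup_nU_n$ meets every $V_n$, so it is dense.

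Define locally constant maps $\varphi_n\colon Y\to[0,1]$ and
$\mu_n\colon Y\to\Prob(B)$ by
\[\varphi_n(gu):=1-\frac{|g|}{R_n},\qquad \mu_n(gu):=\mu(g)
\qquad\text{for }g\in F_n,\ u\in U_n,\]
and by $\varphi_n:=0$, $\mu_n:=\mu(1)$ outside $F_nU_n$. Let $s\in S$ and
$y\in Y$. If $\varphi_n(y)>0$, then $y=gu$ with $u\in U_n$ and $|g|<R_n$, so
that $sy=(sg)u$ with $sg\in F_n$. Therefore
\begin{align}
|\varphi_n(sy)-\varphi_n(y)|&\leq 1/R_n,\label{equation:slow}\\
\varphi_n(y)\,\|\mu_n(sy)-s_\ast\mu_n(y)\|_1&\leq\varphi_n(y)\,\ve.
\label{equation:local}
\end{align}
Both inequalities also hold when $\varphi_n(y)=0$. This is trivial except for
\eqref{equation:slow} when $\varphi_n(sy)>0$, and there we apply the previous
case to $s^{-1}$ and $sy$.

On $O$, set
\[\xi:=\sum_{n\geq1}\Big(\varphi_n\prod_{j<n}(1-\varphi_j)\Big)\mu_n.\]
On $U_m$ we have $\varphi_m=1$. There the terms with $n>m$ vanish, and the
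remaining coefficients add up to $1-\prod_{j\leq m}(1-\varphi_j)=1$. Hence $\xi$
is a locally constant map from $O$ to $\Prob(B)$.

Now fix $s\in S$ and $y$ with $y,sy\in O$. Choose $N$ such that
$y,sy\in U_1\cup\cdots\cup U_N$. Define maps $\xi_n$ from $Y$ to the unit ball
of $\ell^1(\Lambda)$ by
\[\xi_{N+1}:=0,\qquad
\xi_n:=\varphi_n\mu_n+(1-\varphi_n)\xi_{n+1}\quad(n=N,\ldots,1).\]
Then $\xi_1$ is the $N$-th partial sum of $\xi$, so it agrees with $\xi$ at $y$
and at $sy$. We have
\begin{align*}
\xi_n(sy)-s_\ast\xi_n(y)
={}&\varphi_n(y)\big(\mu_n(sy)-s_\ast\mu_n(y)\big)\\
&+(1-\varphi_n(y))\big(\xi_{n+1}(sy)-s_\ast\xi_{n+1}(y)\big)\\
&+(\varphi_n(sy)-\varphi_n(y))\big(\mu_n(sy)-\xi_{n+1}(sy)\big).
\end{align*}
By \eqref{equation:slow} and \eqref{equation:local}, the numbers
$e_n:=\|\xi_n(sy)-s_\ast\xi_n(y)\|_1$ thus satisfy
\[e_n\leq\max\{\ve,e_{n+1}\}+2/R_n.\]
Since $e_{N+1}=0$, we get $e_1\leq\ve+\sum_n2/R_n\leq3\ve$.
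\end{proof}

It remains to pass to an extension on which these maps are continuous.

\begin{proof}[Proof of Theorem \ref{Thm:ext}]
Write $\Lambda$ as an increasing union of finite sets $S_k$, $k\geq1$. Let
$\xi^{(k)}\colon O_k\to\Prob(B_k)$ be given by Lemma \ref{Lem:key} for $S_k$ and
$\ve=1/k$. The set
\[Y_0:=\bigcap_{k\geq1}\bigcap_{\gamma\in\Gamma}\gamma O_k\]
is $\Gamma$-invariant, and it is dense in $Y$ by Baire's theorem. We may thus
regard $C(Y)$ as a subalgebra of $C_b(Y_0)$. Since $\xi^{(k)}$ is locally
constant, the sets
\begin{equation}\label{equation:level}
\{y\in Y_0:\xi^{(k)}(y)(g)>t\}\qquad(k\geq1,\ g\in B_k,\ t\in\IQ)
\end{equation}
are clopen in $Y_0$. Let $D\subset C_b(Y_0)$ be the \Cs-algebra generated by
$C(Y)$ and the indicator functions of all $\Gamma$-translates of these sets. It
is unital, $\Gamma$-invariant, and generated by countably many projections. So
$D=C(X)$ for a totally disconnected compact metrizable $\Gamma$-space $X$, and
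the inclusion $C(Y)\subset D$ induces an equivariant surjection
$\pi\colon X\to Y$. Point evaluation gives a continuous equivariant map
$\iota\colon Y_0\to X$ with dense image, and $\pi\circ\iota=\mathrm{id}_{Y_0}$.

Let $y\in Y_0$ and $x\in\pi^{-1}(y)$. Choose $y_i\in Y_0$ with
$\iota(y_i)\to x$. Applying $\pi$ gives $y_i\to y$, whence $x=\iota(y)$.
Therefore $\pi$ is almost one-to-one. An isolated point of $X$ would be of the
form $\iota(y)$ with $y$ isolated in $Y_0$. A dense subset of a Cantor set has
no isolated points, so $X$ is a Cantor set.

Finally, each function $y\mapsto\xi^{(k)}(y)(g)$ on $Y_0$ is a uniform limit of
linear combinations of indicator functions of the sets \eqref{equation:level},
and so it belongs to $D$. Hence $\xi^{(k)}|_{Y_0}$ extends along $\iota$ to a
continuous map $X\to\Prob(B_k)$. By density, the estimate of Lemma
\ref{Lem:key} holds for this extension at every point of $X$, for all
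$s\in S_k$ and with bound $3/k$. Thus $\Lambda\acts X$ is amenable.
\end{proof}

The proof of Theorem \ref{Thm:AF} is now complete.

\section{Generic amenability in $\Phi$}\label{section:generic}
We first recall the space $\Phi$ from \cite{FSZ}. Let $H$ be a countably
infinite group, and put $\Gamma:=H\times\IF_2$ and $\cC:=\{0,1\}^{\IN}$. A
\emph{subshift} is a non-empty closed subset of $\cC^\Gamma$ invariant under the
action $(\gamma y)(\lambda):=y(\lambda\gamma)$. Let
$\pi_m\colon\cC^\Gamma\to(\{0,1\}^m)^\Gamma$ keep the first $m$ bits of each
entry. Let $S\subset\IF_2$ consist of the two free generators and their
inverses. Joining $\lambda$ to $s\lambda$ for $s\in S$ makes $\Gamma$ a forest,
with path metric $d$.

Let $\cB_n^\ast$ be the family of finite subsets of $\Gamma$ whose connected
components are at mutual distance greater than $n$. A subshift $Y$ is
\emph{$\cB_n^\ast$-irreducible} if for every $m$ there is a finite set
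$\cF\subset\Gamma$ with the following property. Given $y_1,\ldots,y_k\in Y$ and
$E_1,\ldots,E_k\in\cB_n^\ast$ with $\cF E_i\cap E_{i'}=\emptyset$ for
$i\neq i'$, some $y\in Y$ has $\pi_m(y)|_{E_i}=\pi_m(y_i)|_{E_i}$ for all $i$.
The compact metrizable space $\Phi$ is the Vietoris closure of the set of
subshifts which are $\cB_n^\ast$-irreducible for some $n$.

\begin{Thm}[Suzuki \cite{Suz}]
The subshifts on which $\IF_2$ acts amenably form a comeager subset of $\Phi$.
\end{Thm}

We keep Suzuki's strategy of storing a witness in the tail bits and of gluing by
nearest-point projection. The saving comes from replacing probability measures
on the boundary $\partial\IF_2$ by $N$-tuples of boundary points. These already
form a Cantor set, and they can be changed one entry at a time.

\begin{proof}
For $\ve>0$, let $\cU_\ve$ be the set of $Y\in\Phi$ for which there are a finite
set $B\subset\IF_2$ and a continuous map $\xi\colon\cC^\Gamma\to\Prob(B)$ with
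$\|\xi(sy)-s_\ast\xi(y)\|_1<\ve$ for all $y\in Y$ and $s\in S$. This set is
open, and $\IF_2$ acts amenably on every member of $\bigcap_k\cU_{1/k}$. It is
therefore enough to approximate a given $\cB_n^\ast$-irreducible subshift $Y$ by
members of $\cU_\ve$.

Fix an integer $N>4/\ve$. For $v\in((\partial\IF_2)^N)^\Gamma$, call
$j\in\{1,\ldots,N\}$ a \emph{defect} of the edge $\{\lambda,s\lambda\}$ if
$v(s\lambda)_j\neq s\,v(\lambda)_j$. Let $V$ be the set of those $v$ for which
each edge has at most one defect. It is closed and shift invariant. It contains
the point $v(h,g)_j:=gx$, where $x\in\partial\IF_2$ is fixed from now on.

Let $v_1,\ldots,v_k\in V$, and let $E_1,\ldots,E_k\in\cB_{2N}^\ast$ be at mutual
distance greater than $2N$. We claim that the function $w$ on
$E:=\bigcup_iE_i$ given by $w|_{E_i}=v_i|_{E_i}$ extends to a point of $V$.
Each $\lambda$ with $d(\lambda,E)<N$ has a unique nearest point
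$p(\lambda)\in E$, and $\lambda p(\lambda)^{-1}\in\IF_2$. For $\lambda=(h,g)$,
put
\[v(\lambda)_j:=\begin{cases}
\lambda p(\lambda)^{-1}\,w(p(\lambda))_j&\text{if }d(\lambda,E)<j,\\
gx&\text{otherwise.}
\end{cases}\]
Then $v|_E=w$. An edge inside $E$ lies in a single $E_i$, so it has at most one
defect. Consider any other edge. If both ends are at distance less than $j$ from
$E$, they have the same nearest point, so $j$ is not a defect. Nor is $j$ a
defect if both distances are at least $j$. Hence $j$ can be a defect only if the
two distances are $j-1$ and $j$. This happens for at most one $j$, which proves
the claim.

For $z\in\partial\IF_2$, let $b(z)$ be the uniform measure on the prefixes of
$z$ of lengths $0,\ldots,N-1$. Then $\|b(sz)-s_\ast b(z)\|_1\leq2/N$ for
$s\in S$. Since $(sv)(1)=v(s)$, the continuous map
$\eta(v):=\frac1N\sum_{j=1}^Nb(v(1)_j)$ satisfies
\[\|\eta(sv)-s_\ast\eta(v)\|_1\leq 2/N+2/N<\ve
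\quad\text{for all }v\in V,\ s\in S.\]

Now identify $\cC$ with $\{0,1\}^m\times(\partial\IF_2)^N$ by a homeomorphism
which keeps the first $m$ bits, and set $Y_m:=\pi_m(Y)\times V$. By the claim,
$Y_m$ is $\cB^\ast_{\max\{n,2N\}}$-irreducible, so it lies in $\Phi$. The map
$\eta$ on the second factor shows that $Y_m\in\cU_\ve$. Finally
$\pi_m(Y_m)=\pi_m(Y)$, so $Y_m\to Y$ as $m\to\infty$.
\end{proof}

\end{document}
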